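# Mann's conjecture on the probabilistic zeta function of a profinite group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Mann's conjecture that, for every positively finitely generated profinite group $G$, the series $\sum_H\mu(H,G)|G:H|^{-s}$ converges absolutely in a half-plane. More precisely, for every finite or profinite group the sum of the absolute values is at most $\exp\zeta_G(s-c)$, where $\zeta_G$ is the maximal subgroup zeta function and $c$ is an absolute constant. The main step is a proof of Lucchini's conjecture that the Möbius numbers of almost simple groups are polynomially bounded.

## 1. Introduction

Let $G$ be a finite or profinite group. Subgroups of profinite groups are always open. The Möbius function is defined by $\mu(G,G)=1$ and $\sum_{K\ge H}\mu(K,G)=0$ for $H<G$. Put
$$
P_G(s)=\sum_{H\le G}\frac{\mu(H,G)}{|G:H|^s},\qquad
Z_G(s)=\sum_{H\le G}\frac{|\mu(H,G)|}{|G:H|^s},\qquad
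\zeta_G(s)=\sum_{M\text{ maximal}}\frac1{|G:M|^s}.
$$
Let $P(G,k)$ be the probability that $k$ random elements generate $G$ topologically. For finite $G$, Hall [Ha] showed that $P(G,k)=P_G(k)$.

A profinite group is *positively finitely generated* (PFG) if $P(G,k)>0$ for some $k$. By Mann and Shalev [MS], this holds if and only if the number of maximal subgroups of index $m$ is polynomially bounded in $m$. Mann [M1] conjectured that $P(G,k)$ is then interpolated by a natural analytic function on a half-plane. The strong form of the conjecture is as follows.

**Conjecture (Mann [M2]).** *If $G$ is PFG, then $P_G(s)$ converges absolutely in some half-plane. Equivalently, $|\mu(H,G)|$ is polynomially bounded in $|G:H|$, and the number of subgroups of index $m$ with $\mu(H,G)\ne0$ is polynomially bounded in $m$.*

### Previous results

Lucchini proved the conjecture for prosoluble groups [L1]. He reduced the general case first to monolithic groups [L2], and then to the conjecture that both polynomial bounds hold uniformly for supplements to the socle in almost simple groups [L3]. Colombo and Lucchini [CL] proved these bounds for alternating and symmetric groups.

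The groups of Lie type remained open. The Möbius function has been computed for some families of small rank, for example in [DJ, Pi, Z, BDZ]. In unbounded rank, Dalla Volta and Di Gravina [DD] and Di Gravina [D] obtained partial results for general linear groups. In particular, [D] bounds the number of intersections of subspace stabilisers whose lattice of invariant subspaces is a product of chains.

### New results

**Theorem A.** *There is an absolute constant $c>0$ such that, for every finite or profinite group $G$ and every real $s\ge c$,*
$$1+\zeta_G(s)\le Z_G(s)\le\exp\zeta_G(s-c).$$

**Corollary B.** *Mann's conjecture is true. More precisely, let $G$ be PFG, with at most $m^\theta$ maximal subgroups of index $m$ for every $m$, where $\theta\ge0$. Put $s_0=\theta+c+2$. Then*
$$\sum_{|G:H|=m}|\mu(H,G)|\le m^{s_0}\quad\text{for all }m.$$
*The series $P_G(s)$ converges absolutely for $\operatorname{Re}s\ge s_0$, and $P_G(k)=P(G,k)$ for all integers $k\ge s_0$.*

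Theorem A gives more than the conjecture asks for. If $G$ has infinitely many maximal subgroups and $\zeta_G$ has abscissa of convergence $\sigma$, then the abscissa of absolute convergence of $P_G$ lies in $[\sigma,\sigma+c]$.

For an almost simple group $X$ with socle $S$, and real $m\ge1$, put
$$W_X(m)=\sum_{HS=X,\ |X:H|\le m}|\mu(H,X)|,\qquad W_X=W_X(|S|).$$
The next theorem proves Lucchini's conjecture.

**Theorem C.** *There is an absolute constant $c_0$ such that $W_X(m)\le m^{c_0}$ for every finite almost simple group $X$ and every $m\ge1$.*

The proofs use the classification of finite simple groups. We do not compute the constants.

### Method

Harper and Quick [HQ], building on Gaschütz [G], estimate $P(G,k)$ by a product along a chief series. Each factor is governed by a relative zeta function
$$\zeta_{G,N}(s)=\sum_{M\text{ maximal},\ N\not\le M}|G:M|^{-s},$$
which they bound using a uniform estimate for almost simple groups. We apply this idea with Möbius weights. This yields a quantitative form of Lucchini's reduction, proved here in full.

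We also apply the product estimate inside the irreducible subgroups of a group of Lie type. This sets up an induction on the order of the simple group.

Reducible and irreducible subgroups were already separated in [DD, D]. The new ingredient for the reducible ones is a short formula for the indicator function of irreducibility (Section 5), which avoids counting intersections of subspace stabilisers. Its first two factors were suggested by Reineke's Hall algebra method for counting simple representations [R].

## 2. Quoted results

Groups are finite until the end of Section 7, logarithms are to base 2, and $[\,\cdot\,]$ denotes a truth value in $\{0,1\}$. We write $d(G)$ for the least number of generators of $G$, $a(G)$ for the product of the orders of its abelian composition factors, and $r(G)$ for the number of nonabelian factors in a chief series.

We use two facts due to Hall (see [St, §§3.8–3.9]). In a finite poset, $\mu(x,y)$ is the alternating count of chains from $x$ to $y$. In a finite lattice, $\mu(x,y)=0$ unless $x$ is a meet of coatoms and $y$ is a join of atoms of the interval $[x,y]$.

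We also use the following published results.

**(F1)** A nonabelian simple group $T$ is 2-generated, so $|\operatorname{Aut}T|\le|T|^2$. Its order is divisible by 2, and by 3 or 5. The group $\operatorname{Out}T$ is soluble, and its subgroups have boundedly many generators. If $T$ is of Lie type, its proper subgroups have index at least $|T|^\epsilon$, where $\epsilon>0$ depends only on the rank. See [AG], [GLS, §§2.2, 2.5] and [KL, §§5.2–5.3].

**(F2)** (Colombo–Lucchini [CL].) There is an absolute constant $\beta$ such that, if $G$ is alternating or symmetric, then $|\mu(H,G)|\le|G:H|^\beta$ for all $H$, and at most $m^\beta$ subgroups of index $m$ have $\mu(H,G)\neq0$.

**(F3)** (Kovács–Robinson [KR].) A finite completely reducible linear group of degree $n$, over any field, is generated by at most $3n/2$ elements.

**(F4)** (Pyber [Py]; see also [GMP].) A primitive permutation group $G$ of degree $m$ has $a(G)\le m^4$. Hence an irreducible subgroup $J$ of $\mathrm{GL}_e(p)$, with $p$ prime, has $a(J)\le p^{4e}$.

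**(F5)** (Jaikin-Zapirain–Pyber [JP, Proposition 6.1].) There is an absolute constant $\gamma$ such that $\mathrm{GL}_e(p)$ has at most $p^{\gamma de}$ conjugacy classes of $d$-generated irreducible subgroups.

**(F6)** (Borel–Tits; see [GLS, §§2.6, 3.1].) Let $S$ be simple of Lie type in characteristic $p$. If $1\ne U=O_p(N_S(U))$, then $N_S(U)$ is a proper parabolic subgroup. Every proper parabolic subgroup $P$ contains a Sylow $p$-subgroup of $S$ and satisfies $P=N_S(P)=N_S(O_p(P))$.

For a classical simple group $S$, let $V$ be the natural module, of dimension $n$ over $F=\mathbb F_q$. Thus $q$ is a square in the unitary case. Orthogonal groups in characteristic 2 are taken to have even dimension. Let $X$ be almost simple with socle $S$, and let $n>8$. Then $X^0=X\cap\mathrm{P\Gamma L}(V)$ has index at most 2 in $X$.

**(F7)** (Aschbacher [A], Liebeck [Li].) There is an absolute constant $n_0\ge48$ with the following property. If $n\ge n_0$, then $|S|\ge q^{n^2/4}$, and every maximal subgroup $M$ of $X$ not containing $S$ satisfies one of:

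1. $M\cap X^0$ is reducible on $V$;
2. $S=\mathrm{Sp}_n(q)$ with $q$ even, and $M$ is the stabiliser of a quadratic form polarising to the symplectic form;
3. $|M\cap S|\le|S|^{2/3}$.

Indeed, the structures in [KL, Chapter 4] give $|M\cap S|\le|S|^{1/2}q^{O(n\log n)}$ for the geometric subgroups outside cases 1 and 2. The nongeometric ones have order at most $\max\{q^{3n},(n+2)!\}$ by [Li].

**Lemma 2.1.** *Let $L$ be a finite subgroup of $\mathrm{GL}_n(\overline{\mathbb F}_p)$. Then $r(L)\le3n$. If $O_p(L)=1$, then $d(L)\le3n/2$.*

*Proof.* If $O_p(L)=1$, then $L$ acts faithfully on the direct sum of the composition factors of the natural module, so (F3) applies.

For general $L$, let $P$ be a Sylow $\ell$-subgroup with $\ell\ne p$. Then $d(P)\le3n/2$. A nonabelian chief factor $A/B$ of order divisible by $\ell$ is not $\ell$-nilpotent. By Tate's theorem [Hu, IV.4.7], its intersection with $PB/B$ is therefore not contained in $\Phi(PB/B)$. Hence $d(PA/A)<d(PB/B)$, and a chief series has at most $3n/2$ such factors. Take $\ell=2$ if $p$ is odd, and $\ell=3,5$ if $p=2$. ∎

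## 3. A norm on functions of subgroups

For $H\le G$, define functions on the subgroups of $G$ by
$$e_H(K)=[K\le H],\qquad\delta_H(K)=[K=H].$$
Then
$$e_He_L=e_{H\cap L},\qquad\delta_H=\sum_{L\le H}\mu(L,H)e_L.$$

Let $\mathcal U$ be an *upper set*, that is, a set of subgroups closed under passing to overgroups. The restrictions of the $e_H$ with $H\in\mathcal U$ form a basis of the real functions on $\mathcal U$, by unitriangularity. All other $e_H$ vanish on $\mathcal U$. If $f=\sum_{H\in\mathcal U}f_He_H$ on $\mathcal U$, define
$$\|f\|_{\mathcal U}=\sum_{H\in\mathcal U}|f_H|.$$
The following properties are immediate.

- If $f=\sum_i\lambda_ie_{H_i}$ on $\mathcal U$, then $\|f\|_{\mathcal U}\le\sum_{i:\,H_i\in\mathcal U}|\lambda_i|$.
- $\|f+g\|_{\mathcal U}\le\|f\|_{\mathcal U}+\|g\|_{\mathcal U}$ and $\|fg\|_{\mathcal U}\le\|f\|_{\mathcal U}\|g\|_{\mathcal U}$.
- $\|\delta_G\|_{\mathcal U}=\sum_{H\in\mathcal U}|\mu(H,G)|$.

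**Lemma 3.1.** *Let $L\le\Gamma\le G$ and $k=|G:\Gamma|$. There is a family $(G_\sigma)$ of $|\Gamma:L|^{k-1}$ subgroups of $G$ such that, whenever $K\Gamma=G$,*
$$[K\cap\Gamma\le L]=\sum_\sigma e_{G_\sigma}(K).$$

*Proof.* Let $\sigma$ range over the subsets of $G/L$ that contain the point $L$ and meet every fibre of $G/L\to G/\Gamma$ exactly once. Let $G_\sigma$ be the setwise stabiliser.

The group $K$ is transitive on $G/\Gamma$. If it stabilises $\sigma$, then $K\cap\Gamma$ fixes the point $L$, and $\sigma$ is the $K$-orbit of that point. Conversely, if $K\cap\Gamma\le L$, then this orbit is one of the sets $\sigma$. ∎

## 4. Chief factors

For $N\trianglelefteq G$, a *supplement* to $N$ is a subgroup $H$ with $HN=G$. Put
$$Z_{G,N}(s)=\sum_{HN=G}|\mu(H,G)|\,|G:H|^{-s}.$$

**Lemma 4.1.** *If $G=N_0>\dots>N_l=1$ is a chief series, then for all real $s$,*
$$Z_G(s)\le\prod_{i=1}^lZ_{G/N_i,\,N_{i-1}/N_i}(s).$$

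*Proof.* For $N\trianglelefteq G$ we have
$$\delta_G=\Big(\sum_{L\ge N}\mu(L,G)e_L\Big)\Big(\sum_{HN=G}\mu(H,G)e_H\Big).$$
Indeed, the first factor takes the value $[KN=G]$ at $K$, and the second agrees with $\delta_G$ on supplements. In each term $HL=G$, so $|G:H\cap L|=|G:H||G:L|$. Hence $Z_G(s)\le Z_{G/N}(s)Z_{G,N}(s)$, and the lemma follows by induction. ∎

Suppose that $N$ is an abelian minimal normal subgroup. Its proper supplements are its complements. These are maximal subgroups, and there are at most $|N|^{d(G)}$ of them. So
$$Z_{G,N}(s)=1+\zeta_{G,N}(s),\qquad Z_{G,N}(0)\le|N|^{d(G)+1}.\tag{1}$$

Now let $N=T_1\times\dots\times T_k$ be a nonabelian minimal normal subgroup, with $T=T_1$ simple. Let $\Gamma=N_G(T)$, and let $\rho:\Gamma\to\operatorname{Aut}T$ be the conjugation action. We call $X=\rho(\Gamma)$ the almost simple group *associated* with $N$. Call a supplement $H$ *full* if $\rho(H\cap\Gamma)=X$. Let $\mathcal K$ be the set of full complements to $N$ that are maximal subgroups of $G$.

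**Proposition 4.2.** *We have $|\mathcal K|\le|N|^2\log|G|$. For all $m\ge1$,*
$$\sum_{HN=G,\ H\notin\mathcal K,\ |G:H|\le m}|\mu(H,G)|\le m^{21}W_X(m).$$

*Proof.* The subgroups in the sum form an upper set $\mathcal U$, because complements are minimal among supplements.

Any supplement $H$ permutes the $T_i$ transitively. Hence $H\Gamma=G$, and the projections of $H\cap N$ to the $T_i$ all have the same order. Also $\rho(H\cap\Gamma)T=X$.

Full supplements form an upper set. So on $\mathcal U$ we have $\delta_G=\varphi\psi$, where
$$\varphi(H)=[H\text{ is full}],\qquad\psi=\sum_{H\text{ full}}\mu(H,G)e_H.$$

*Step 1: $\|\varphi\|_{\mathcal U}\le mW_X(m)$.* We have
$$\varphi(H)=\sum_{Y\le X}\mu(Y,X)\,[H\cap\Gamma\le\rho^{-1}(Y)].$$
If the bracket is nonzero for some $H\in\mathcal U$, then $YT=X$ and
$$m\ge|N:H\cap N|\ge|T:Y\cap T|^k=|X:Y|^k.$$
By Lemma 3.1, each such bracket is a sum of $|X:Y|^{k-1}\le m$ functions $e_L$. This proves the bound.

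*Step 2: $\|\psi\|_{\mathcal U}\le m^{20}$.* If $H$ is full, the projection of $H\cap N$ to $T$ is normalised by $X$. So either $H$ is a complement, or $D=H\cap N$ is a subdirect product of the $T_i$. In the second case call $H$ *diagonal*. This includes $H=G$.

For diagonal $H$, the group $D$ is a direct product of full diagonal subgroups over the parts of a partition of $\{1,\dots,k\}$. The partition is $G$-invariant, so it is determined by the block $\Delta$ containing 1. Given $\Delta$, there are at most $|\operatorname{Aut}T|^k\le|N|^2$ choices for $D$. Since $D$ is self-normalising in $N$, we have $H=N_G(D)$.

Consider a chain $H_0<H_1<\dots<H_j=G$ of diagonal supplements, with corresponding $D_i$ and $\Delta_i$. Each diagonal factor of $D_i$ equals the projection of $D_0$ to the support of that factor. So the chain is determined by $D_0$ and the blocks $\Delta_0\supsetneq\Delta_1\supsetneq\cdots$. The block sizes at least halve at each step. The number of such chains is therefore at most
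$$|N|^2\,2^{k}\,2^{k+k/2+\cdots}\le8^k|N|^2\le|N|^3.$$
Thus there are at most $|N|^3$ diagonal supplements, and the sum of $|\mu(H,G)|$ over them is at most $|N|^3$.

Now let $H\notin\mathcal K$ be a full complement with $\mu(H,G)\ne0$. All subgroups properly containing $H$ are diagonal, so $|\mu(H,G)|\le|N|^3$. Moreover, $H$ is an intersection of maximal subgroups that contain it properly. Intersecting these one at a time shows that $H$ is the intersection of two diagonal supplements. So there are at most $|N|^6$ such $H$.

It follows that $\|\psi\|_{\mathcal U}\le|N|^3+|N|^9\le|N|^{10}$. This is at most $m^{20}$ if $m\ge|N|^{1/2}$. Every proper full supplement has index at least $|N|^{1/2}$, so for smaller $m$ the norm is 1.

Steps 1 and 2 give the stated inequality.

*Step 3: counting $\mathcal K$.* A full complement $H$ defines an epimorphism $\eta:\Gamma\to X$ by $\eta(hx)=\rho(h)$, for $h\in H\cap\Gamma$ and $x\in N$. This determines the subgroup
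$$L=\{g\in\Gamma:\eta(g)=\rho(g)\}=(H\cap\Gamma)T_2\cdots T_k,$$
of index $|T|$ in $\Gamma$. By Lemma 3.1, $H$ lies in one of the $|T|^{k-1}$ groups $G_\sigma$ attached to $L$. This $G_\sigma$ is a supplement with $G_\sigma\cap\Gamma\le L$. So $G_\sigma\cap N$ projects trivially to $T_1$, and is therefore trivial. Hence $H=G_\sigma$.

By the Jordan–Hölder theorem, the kernel of an epimorphism $\Gamma\to X$ is the centraliser of a factor in any fixed chief series of $\Gamma$. So there are at most $\log|G|$ kernels. Each arises from $|\operatorname{Aut}X|\le|\operatorname{Aut}T|\le|T|^2$ epimorphisms. Thus $|\mathcal K|\le|T|^{k+1}\log|G|\le|N|^2\log|G|$. ∎

Taking $m=|N|$ gives $Z_{G,N}(0)\le|N|^{21}W_X\log|G|$. Define
$$h(K)=a(K)^{d(K)+1}(\log|K|)^{r(K)}.$$
Lemma 4.1 and (1) now give the following.

**Corollary 4.3.** *Let $A_1,\dots,A_r$ be the nonabelian factors in a chief series of $K$, with associated almost simple groups $X_1,\dots,X_r$. Then*
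$$\sum_{H\le K}|\mu(H,K)|\le h(K)\prod_{i=1}^r|A_i|^{21}W_{X_i}.$$

## 5. The indicator function of irreducibility

In this section $S$ is a classical simple group whose natural module $V$ has dimension $n\ge48$ over $F=\mathbb F_q$, of characteristic $p$.

**Lemma 5.1.** *Let $U\le V$ and $k=\min(\dim U,\operatorname{codim}U)$. The $S$-orbit of $U$ has length at least $q^{kn/32}$.*

*Proof.* Assume $k\ge1$. In the linear case the orbit has length at least $q^{k(n-k)}$.

In the other cases, replace $U$ by $U^\perp$ if necessary, so that $\dim U=k$. Let $I$ be the isometry group and put $j=\lceil k/8\rceil$. Choose independent vectors $u_1,\dots,u_j\in U$, with span $U_0$. Let $U_1$ be a complement to $U_0\cap U_0^\perp$ in $U_0^\perp$, so that $\dim U_1\ge n-2j$.

The space $U_1$ contains at least $q^{n-2j-2}$ singular vectors, counting 0. This follows from Warning's bound that a quadratic form in $t$ variables over $\mathbb F_u$ has at least $u^{t-2}$ zeros. In the unitary case, apply it over the subfield of order $\sqrt q$.

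For each singular $w\in U_1$ and each $i$, Witt's lemma gives an element of $I$ that fixes $u_1,\dots,u_{i-1}$ and sends $u_i$ to $u_i+w$. So the $I$-orbit of $(u_1,\dots,u_j)$ has length at least $q^{j(n-2j-2)}$.

Each image of $U$ contains $q^{jk}$ tuples of length $j$. Also $S$ is the image of a subgroup of index at most $q^2$ in $I$. Hence the $S$-orbit of $U$ has length at least
$$q^{j(n-k-2j-2)-2}\ge q^{j(n/2-2j-4)}\ge q^{jn/4}\ge q^{kn/32},$$
using $j\le n/16+1$ and $n\ge48$. ∎

**Proposition 5.2.** *Let $S\le Y\le\mathrm{P\Gamma L}(V)$ and $m\ge1$. Let $\mathcal U$ be the set of subgroups of index at most $m$ in $Y$. The function $\operatorname{irr}(K)=[K\text{ is irreducible on }V]$ satisfies*
$$\|\operatorname{irr}\|_{\mathcal U}\le m^{1056}.$$

*Proof.* For $K\le Y$, let $\widetilde K$ be its full preimage in $\mathrm{\Gamma L}(V)$, and regard $V$ as an $\mathbb F_p\widetilde K$-module. Since $\widetilde K$ contains the scalars, the submodules are exactly the $K$-invariant $F$-subspaces. For the same reason, the endomorphism ring $E(K)$ of this module is a subring of $\operatorname{End}_F(V)$.

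We construct three functions, each equal to 1 when $K$ is irreducible.

*Flags.* Put
$$f_1(K)=\sum_{\mathcal F}(-1)^{|\mathcal F|}\,[K\text{ fixes }\mathcal F],$$
where $\mathcal F$ ranges over the chains of proper nonzero subspaces, including the empty chain. Then $-f_1(K)$ is the Möbius number $\mu(0,V)$ of the submodule lattice. So $f_1(K)=0$ unless $V$ is a sum of minimal submodules, that is, unless $V$ is semisimple.

*Decompositions.* Let $\nu_k(V)$ be the number of ordered decompositions $V=V_1\oplus\dots\oplus V_k$ into nonzero submodules. Put
$$f_2(K)=\sum_{k\ge1}\frac{(-1)^{k-1}}k\,\nu_k(V).$$
For positive integers $t$, the polynomial $z_V(t)=\sum_{k\ge1}\binom tk\nu_k(V)$ counts ordered decompositions into $t$ possibly zero submodules. It satisfies $z_V(0)=0$ and $z_V'(0)=f_2(K)$.

Suppose that $V=A\oplus B$, where $A$ and $B$ are nonzero submodules with no common composition factor. Every submodule is then the direct sum of its intersections with $A$ and $B$. So $z_V=z_Az_B$ has a double zero at 0. Thus $f_2(K)=0$ whenever $V$ is semisimple but not homogeneous.

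*Simple subrings.* Let $\mathcal R$ be the poset of simple subrings of $\operatorname{End}_F(V)$ containing the identity. Put
$$\lambda_R=\sum_{R'\subseteq R,\ R'\text{ a field}}\mu_{\mathcal R}(R',R),\qquad f_3(K)=\sum_{R\in\mathcal R}\lambda_R\,[R\subseteq E(K)].$$
If $V\cong U^b$ with $U$ simple, then $E(K)\cong M_b(\operatorname{End}U)$ belongs to $\mathcal R$. Möbius inversion then gives
$$f_3(K)=[E(K)\text{ is a field}]=[b=1].$$

Together these observations prove that
$$\operatorname{irr}=f_1f_2f_3.\tag{2}$$
Fixing a flag, fixing an ordered decomposition and centralising a subring are all conditions of the form $K\le H$. So we can bound the three norms by counting terms.

*The norm of $f_1$.* Put $\kappa=\lfloor32(\log_qm)/n\rfloor$. Suppose that the stabiliser of a flag belongs to $\mathcal U$. By Lemma 5.1, each member of the flag has dimension or codimension at most $\kappa$.

The members of dimension at most $\kappa$ can be specified by a $\kappa$-tuple of vectors and a subset of $\{1,\dots,\kappa\}$. This gives at most $(2q^n)^\kappa\le m^{64}$ possibilities. The same bound holds for the other members, by duality. So there are at most $m^{128}$ such flags, and $\|f_1\|_{\mathcal U}\le m^{128}$.

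*The norm of $f_2$.* An ordered decomposition is determined by the two flags formed by the sums $V_1+\dots+V_i$ and the sums $V_i+\dots+V_k$. Its stabiliser fixes both flags. So $\|f_2\|_{\mathcal U}\le m^{256}$.

*The norm of $f_3$.* The sum $\sum_R|\lambda_R|$ is at most the number of chains in $\mathcal R$. Each member of $\mathcal R$ is a matrix ring over a finite field. It is therefore generated by three elements: a generator of its centre, a diagonal matrix unit and a cyclic permutation matrix.

If $R'\subsetneq R$ in $\mathcal R$, then $|R'|\le|R|^{1/2}$. Indeed, write $R'=M_b(D)$ with $D$ a field. The matrix units of $R'$ identify $R$ with $M_b(C)$, where $C$ is their centraliser in $R$. Here $C\supsetneq D$ is a vector space over $D$ of dimension at least 2.

So the number of descending chains starting at $\operatorname{End}_F(V)$ is at most
$$q^{3n^2(1+1/2+1/4+\cdots)}=q^{6n^2}.$$
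Hence $\|f_3\|_{\mathcal U}\le2q^{6n^2}\le q^{7n^2}$.

If $m\ge q^{n^2/96}$, then $\|f_3\|_{\mathcal U}\le m^{672}$, and (2) gives the result.

Suppose instead that $m<q^{n^2/96}$. A reducible homogeneous semisimple module has a submodule of dimension between $n/3$ and $n/2$. By Lemma 5.1, this cannot occur for $K\in\mathcal U$. So $\operatorname{irr}=f_1f_2$ on $\mathcal U$, and the result again follows. ∎

## 6. Groups of Lie type

Let $X$ be almost simple with socle $S$, and let $\mathcal S_m$ be the upper set of supplements to $S$ of index at most $m$. Thus $W_X(m)=\|\delta_X\|_{\mathcal S_m}$. We count the Tits group as sporadic.

**Proposition 6.1.** *There are absolute constants $C>0$ and $0<\epsilon<1$ with the following property. If $S$ is of Lie type, there is a set $\mathcal I$ of supplements to $S$, containing $X$, such that:*

(a) *the indicator function of $\mathcal I$ satisfies $\|1_{\mathcal I}\|_{\mathcal S_m}\le m^C$ for all $m\ge1$;*

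(b) *$|\mathcal I|\le|S|^C$;*

(c) *$|X:K|\ge|S|^\epsilon$ for all $K\in\mathcal I\setminus\{X\}$;*

(d) *$h(K)\le|S|^C$ for all $K\in\mathcal I$.*

*Proof.* All implied constants are absolute.

**Case 1: $S$ is classical of dimension $n\ge n_0$.** For $K\le X$ write $K^0=K\cap X^0$.

If $S$ is symplectic and $q$ is even, let $\mathcal Q$ be the set of the $q^n$ quadratic forms polarising to the symplectic form. A semisimilarity $g$ with $(gv,gw)=\lambda(v,w)^\tau$ acts on $\mathcal Q$ by $(gQ)(v)=\lambda Q(g^{-1}v)^\tau$. Scalars act trivially, so $X$ acts on $\mathcal Q$. The $S$-orbits have lengths $(q^n\pm q^{n/2})/2\ge q^{n/2}$. For all other $S$, put $\mathcal Q=\varnothing$.

Let $\mathcal I$ consist of the supplements $K$ such that $K^0$ is irreducible and $K$ fixes no member of $\mathcal Q$.

(a) An irreducible group fixes at most one member of $\mathcal Q$, since the sum of two distinct fixed forms vanishes exactly on an invariant hyperplane. Write $X_Q$ for the stabiliser of $Q$. For supplements $K$ we obtain
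$$1_{\mathcal I}(K)=\operatorname{irr}(K^0)\Big(1-\sum_{Q\in\mathcal Q}e_{X_Q}(K)\Big).$$
On $\mathcal S_m$, the second factor has norm 1 if $m<q^{n/2}$, and norm at most $1+m^2\le m^3$ otherwise.

For $K\in\mathcal S_m$ we have $KX^0=X$ and $|X^0:K^0|\le m$. Apply Proposition 5.2 to $X^0$. It expresses $\operatorname{irr}(K^0)$ as a combination of brackets $[K\cap X^0\le L]$ with $|X^0:L|\le m$, whose coefficients have absolute sum at most $m^{1056}$. Since $|X:X^0|\le2$, Lemma 3.1 writes each bracket as a sum of at most $m$ functions $e_H$. So $\|1_{\mathcal I}\|_{\mathcal S_m}\le m^{1060}$.

(b) Write $q=p^f$. For $K\in\mathcal I$, let $J$ be the full preimage of $K^0$ in $\mathrm{\Gamma L}(V)$. It contains $F^\times$, so it is an irreducible subgroup of $\mathrm{GL}_{nf}(p)$. In particular $O_p(J\cap\mathrm{GL}(V))=1$, and Lemma 2.1 gives
$$d(J)\le3n/2+1\le2n.$$
By (F5), these groups $J$ lie in at most $q^{2\gamma n^2}$ conjugacy classes of $\mathrm{GL}_{nf}(p)$.

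Fix one such $J$. If a conjugate $J^g$ contains $F^\times$, then $(F^\times)^{g^{-1}}$ is one of the at most $|J|$ cyclic subgroups of $J$. The normaliser of $F^\times$ in $\mathrm{GL}_{nf}(p)$ is $\mathrm{\Gamma L}(V)$. So there are at most $|\mathrm{\Gamma L}(V)|^2$ such elements $g$.

There are therefore $q^{O(n^2)}$ possibilities for $K^0$. Since $K$ is generated by $K^0$ and one further element, $|\mathcal I|\le q^{O(n^2)}\le|S|^{O(1)}$.

(c) Let $K\in\mathcal I\setminus\{X\}$, and let $M$ be a maximal subgroup containing $K$. Then $M$ does not contain $S$, and cases 1 and 2 of (F7) are excluded. So $|X:K|\ge|S:M\cap S|\ge|S|^{1/3}$.

(d) With $J$ as in (b), we have $d(K)\le2n+1$, and $a(K)\le2a(J)\le2q^{4n}$ by (F4). Lemma 2.1 gives $r(K)\le r(J\cap\mathrm{GL}(V))\le3n$. Finally $\log|K|\le q^{O(n)}$. Thus $h(K)\le q^{O(n^2)}\le|S|^{O(1)}$.

**Case 2: all other $S$.** The rank is now bounded. The adjoint representation embeds $S$ in $\mathrm{GL}_D(\overline{\mathbb F}_p)$ with $D$ bounded, where $p$ is the defining characteristic.

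Let $\mathcal I$ consist of the supplements that normalise no proper parabolic subgroup of $S$. Property (c) follows from (F1).

We claim that $O_p(K\cap S)=1$ for $K\in\mathcal I$. Otherwise, put $U_0=O_p(K\cap S)$ and $U_{i+1}=O_p(N_S(U_i))$. These nontrivial $p$-groups form an increasing sequence and are normalised by $K$. The sequence stabilises at some $U$. By (F6), $N_S(U)$ is a proper parabolic subgroup normalised by $K$, a contradiction.

By Lemma 2.1 and (F1), both $d(K)$ and $r(K)$ are therefore bounded for $K\in\mathcal I$. Since $|X|\le|S|^2$, this proves (b) and (d).

For (a), we first bound the length of chains of intersections of parabolic subgroups. Let $A=M_D(\overline{\mathbb F}_p)$, and let $\pi:S\to\operatorname{End}(A)$ be the linear action by conjugation.

Let $P$ be a proper parabolic subgroup. The span $B$ of $\{u-1:u\in O_p(P)\}$ is a nilpotent subalgebra of $A$. So $S\cap(1+B)$ is a $p$-group that contains $O_p(P)$ and is normalised by $P$. As $P$ contains a Sylow $p$-subgroup of $S$, this group lies in $P$, and hence equals $O_p(P)$. By (F6), $P$ is therefore exactly the stabiliser of $B$ in $S$.

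Thus $P$ is the preimage under $\pi$ of a linear subspace of $\operatorname{End}(A)$, and the same holds for any intersection of parabolic subgroups. Such an intersection is determined by the linear span of its image. A chain of these intersections therefore has at most $b=D^4$ terms.

Let $\mathcal C$ be the poset of supplements that are intersections of groups $N_X(P)$, with $P$ proper parabolic. Include $X$ as the empty intersection. If $H<H'$ are supplements, then $H\cap S<H'\cap S$. So chains in $\mathcal C$ have at most $b$ terms, and every member of $\mathcal C$ is an intersection of at most $b$ groups $N_X(P)$. There are $O(|S|)$ parabolic subgroups. Hence $\mathcal C$ has at most $|S|^{O(1)}$ members and at most $|S|^{O(1)}$ chains.

Every supplement $K$ lies in a least member of $\mathcal C$, and this member is $X$ exactly when $K\in\mathcal I$. So, on supplements,
$$1_{\mathcal I}=\sum_{H\in\mathcal C}\mu_{\mathcal C}(H,X)e_H.$$
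By Hall's chain formula, $\|1_{\mathcal I}\|_{\mathcal S_m}\le|S|^{O(1)}$. This proves (a) for $m\ge|S|^\epsilon$. For smaller $m$, (F1) gives $\mathcal S_m=\{X\}$, and the norm is 1. ∎

## 7. Proofs of the main results

### Proof of Theorem C

By (F2), there is a constant $c_1$ such that $W_X(m)\le m^{c_1}$ for all $m\ge1$ whenever the socle of $X$ is alternating or sporadic. The finitely many such groups not covered by (F2) are absorbed into the constant, since $W_X(m)=1$ for $m<2$. Enlarge $c_1$ so that
$$\epsilon c_1\ge2C+22,$$
with $C$ and $\epsilon$ as in Proposition 6.1.

We first prove that $W_X\le|S|^{c_1}$ for every almost simple group $X$ with socle $S$, by induction on $|S|$. We may assume that $S$ is of Lie type. With $\mathcal I$ as in Proposition 6.1,
$$\delta_X=1_{\mathcal I}-\sum_{K\in\mathcal I\setminus\{X\}}\delta_K.\tag{3}$$

Let $K\in\mathcal I\setminus\{X\}$. Since $X/S$ is soluble, the product of the orders of the nonabelian chief factors $A_i$ of $K$ is at most $|K\cap S|\le|S|^{1-\epsilon}$. The inductive hypothesis therefore applies to their associated almost simple groups, and gives $W_{X_i}\le|A_i|^{c_1}$. By Corollary 4.3 and property (d),
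$$\sum_{H\le K}|\mu(H,K)|\le|S|^{C+21+(1-\epsilon)c_1}.$$
Take norms in (3) on the set of all supplements. Properties (a) and (b) give
$$W_X\le|S|^C+|S|^{2C+21+(1-\epsilon)c_1}\le|S|^{2C+22+(1-\epsilon)c_1}\le|S|^{c_1}.$$
This completes the induction.

Now let $S$ be of Lie type and let $m\ge1$. If $m\ge|S|^\epsilon$, then $W_X(m)\le W_X\le m^{c_1/\epsilon}$. If $m<|S|^\epsilon$, then $\delta_X=1_{\mathcal I}$ on $\mathcal S_m$ by (c), so $W_X(m)\le m^C$ by (a). The theorem holds with $c_0=c_1/\epsilon$. ∎

### Proof of Theorem A

The lower bound holds because $\mu(M,G)=-1$ for maximal subgroups $M$.

Put $b=c_0+21$ and $c=b+3$. We claim that, for every minimal normal subgroup $N$ of a finite group $G$ and every $s\ge c$,
$$Z_{G,N}(s)\le1+\zeta_{G,N}(s-c).\tag{4}$$

For abelian $N$ this follows from (1). Let $N$ be nonabelian, so that $N\not\le\Phi(G)$. The least index $m_0\ge2$ of a proper supplement is attained by a maximal subgroup not containing $N$. The members of $\mathcal K$ contribute at most $\zeta_{G,N}(s)$ to $Z_{G,N}(s)$. So Proposition 4.2 and Theorem C give
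$$
\begin{aligned}
Z_{G,N}(s)-1&\le\zeta_{G,N}(s)+\sum_{m\ge m_0}m^{b-s}\\
&\le\zeta_{G,N}(s)+m_0^{-(s-b-2)}\sum_{m\ge2}m^{-2}\\
&\le2\,\zeta_{G,N}(s-b-2)\\
&\le\zeta_{G,N}(s-c).
\end{aligned}
$$
This proves (4).

Let $G=N_0>\dots>N_l=1$ be a chief series. For each maximal subgroup $M$ there is exactly one $i$ with $N_i\le M$ and $N_{i-1}\not\le M$. Hence $\zeta_G=\sum_i\zeta_{G/N_i,\,N_{i-1}/N_i}$. By Lemma 4.1 and (4),
$$Z_G(s)\le\prod_{i=1}^l\big(1+\zeta_{G/N_i,\,N_{i-1}/N_i}(s-c)\big)\le\exp\zeta_G(s-c).$$

Finally, let $G$ be profinite. Any finitely many open subgroups contain a common open normal subgroup $N$, and $\mu(H,G)=\mu(H/N,G/N)$ for $H\ge N$. Therefore
$$Z_G(s)=\sup_NZ_{G/N}(s)\le\exp\zeta_G(s-c).\qquad∎$$

### Proof of Corollary B

An exponent $\theta$ exists for every PFG group by [MS]. We have
$$\zeta_G(\theta+2)\le\sum_{m\ge2}m^{-2}<\ln2.$$
Theorem A gives $Z_G(s_0)<2$, which proves absolute convergence. The term $H=G$ contributes 1, so the subgroups of any index $m\ge2$ contribute less than 1. This is the stated bound.

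For an integer $k\ge s_0$, Hall's formula and dominated convergence give
$$P(G,k)=\lim_NP(G/N,k)=\lim_N\sum_{H\ge N}\frac{\mu(H,G)}{|G:H|^k}=P_G(k),$$
where $N$ runs through a descending base of open normal subgroups. ∎
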